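\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{algorithm}[thm]{Algorithm}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\BIS}{\#\mathrm{BIS}}
\newcommand{\Ferro}{\mathrm{Ferro}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ber}{\mathrm{Ber}}
\newcommand{\x}{\mathsf{x}}
\newcommand{\y}{\mathsf{y}}
\newcommand{\z}{\mathsf{z}}

\title{A Dichotomy for Approximating the Ferromagnetic Ising Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The trivariate Ising polynomial $Z(G;\x,\y,\z)$ is the partition function of a two-state spin system with constant interactions and a constant external field. L.~A.~Goldberg, M.~Jerrum and M.~Paterson asked at which positive points it can be approximated in polynomial time. In the ferromagnetic region $\x\z>1$, the known algorithms and hardness results do not meet.

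We prove a dichotomy for the whole of this region. At every positive rational ferromagnetic point, either the polynomial has a fully polynomial randomized approximation scheme, or approximating it is equivalent to $\BIS$, the problem of counting independent sets in bipartite graphs. Loops and parallel edges are allowed, and they are not needed when $\min\{\x,\z\}<1$. The two cases are separated by the finiteness of a susceptibility.

We also settle the conjecture of J.~Liu, P.~Lu and C.~Zhang that there is a single critical field. It is true when the field parameter is an upper bound on local fields. For a uniform field it is false unless $\BIS$ can be approximated: as the field grows, the problem can alternate between easy and hard any prescribed number of times.
\end{abstract}

\maketitle

\section{Introduction}

A two-state spin system assigns a spin $0$ or $1$ to each vertex of a graph $G$. When the interactions and the external field are the same everywhere, its partition function is the trivariate Ising polynomial
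\[
Z(G;\x,\y,\z)=\sum_{S\subseteq V(G)}\x^{|E_G(S)|}\,\y^{|S|}\,\z^{|E_G(\bar S)|}\,.
\]
T.~Kotek \cite{Kot12} showed that exact evaluation is $\#\mathbf{P}$-hard outside a set of low dimension, even on bipartite planar graphs. At a positive point $(\x,\y,\z)=(\beta,\lambda,\gamma)$, the main question is therefore whether there is a fully polynomial randomized approximation scheme (FPRAS). The classification of these points was begun by L.~A.~Goldberg, M.~Jerrum and M.~Paterson \cite{GJP03}.

In the anti-ferromagnetic region $\beta\gamma<1$, the dividing line is the uniqueness threshold on regular trees. There is an approximation scheme on one side of it \cite{LLY13}, and the problem is $\mathbf{NP}$-hard on the other \cite{SS14,GSV16}.

The ferromagnetic region $\beta\gamma>1$ has remained open. For $\beta=\gamma$, M.~Jerrum and A.~Sinclair \cite{JS93} gave an FPRAS in every field, so by symmetry let $\beta<\gamma$. All of these problems reduce to $\BIS$ \cite{GJ07}, the canonical approximate counting problem that is neither known to be tractable nor known to be $\mathbf{NP}$-hard \cite{DGGJ04,LY26}. An FPRAS exists for $\lambda\le\sqrt{\gamma/\beta}$ by \cite{GJP03}. J.~Liu, P.~Lu and C.~Zhang \cite{LLZ14} extended this to $\lambda\le\gamma/\beta$, and proved $\BIS$-hardness for all sufficiently large $\lambda$. For $\beta\le1$, H.~Guo and P.~Lu \cite{GL18} gave a deterministic scheme when
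\[
\lambda<(\gamma/\beta)^{(\Delta_c+1)/2},\qquad \Delta_c=\frac{\sqrt{\beta\gamma}+1}{\sqrt{\beta\gamma}-1}\,.
\]
Further algorithms appear in \cite{GLL20,FGY26a,FGY26b}. If vertices may have different fields in $(0,\lambda]$, hardness is known for $\lambda>(\gamma/\beta)^{(\lfloor\Delta_c\rfloor+2)/2}$; see \cite{LLZ14,GL18}. For a uniform field and $\beta\le 1$, the known hardness bound is larger.

Liu, Lu and Zhang conjectured that each pair $\beta<\gamma$ has a critical field, with an FPRAS below it and $\BIS$-equivalence above it. Guo and Lu showed that neither their bound nor its integral counterpart is the exact threshold for correlation decay, and left the range between them as an open problem.

We show that no ferromagnetic point has a complexity strictly between the two known ones. Graphs may have loops and parallel edges unless they are called simple.

\begin{thm}[Dichotomy for the ferromagnetic Ising polynomial]\label{th:A}
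Let $\beta,\lambda,\gamma$ be positive rationals with $\beta\gamma>1$. Then $Z(G;\beta,\lambda,\gamma)$ has an FPRAS, or approximating it is $\BIS$-equivalent. If $\min\{\beta,\gamma\}<1$, the same holds for the problem restricted to simple graphs.
\end{thm}

The criterion is given in Definition~\ref{def:chi} and Theorem~\ref{th:precise}. One attaches leaves with a fixed small field to a graph, and takes the largest eigenvalue of the covariance matrix of their spins. If this is bounded over all graphs, an explicit Markov chain mixes rapidly on every graph. If it exceeds a certain constant on even one graph, that graph generates a first-order phase transition and the problem is $\BIS$-hard. The criterion is not a closed formula in $\beta,\lambda,\gamma$, and we do not know whether it is decidable.

The conjecture of a single critical field has two readings, and they have different answers.

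\begin{thm}[Sharp threshold for bounded fields]\label{th:B}
Let $\beta<\gamma$ be positive rationals with $\beta\gamma>1$. There is a real number $\lambda^*\ge1$ such that, for rational $\lambda>0$, the partition function with local fields in $(0,\lambda]$ has an FPRAS if $\lambda\le\lambda^*$, and is $\BIS$-equivalent if $\lambda>\lambda^*$.
\end{thm}

\begin{thm}[No threshold for a uniform field]\label{th:C}
For every $k$ there are positive rationals $\beta<1<\gamma$ with $\beta\gamma>1$, and positive rationals $\lambda_1<\dots<\lambda_{2k}$, such that $Z(G;\beta,\lambda_i,\gamma)$ is $\BIS$-equivalent for odd $i$, even on simple graphs, and has an FPRAS for even $i$.
\end{thm}

Our Markov chain is a relative of the Swendsen--Wang chain \cite{SW87,ES88}. Its analysis follows the variance conservation method of Y.~Chen and R.~Eldan \cite{CE22}; see also \cite{ALO20}, and \cite{CCYZ25} for polynomial bounds at a critical point. Two ingredients make the method fit here. We split each edge into three outcomes, all of which can be simulated in the same uniform field. We then use an exchange argument, so that covariances need to be bounded only at vertices where the field has already been lowered. These are the vertices at which a reduction has room to attach gadgets.

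Gadgets with two phases go back to A.~Sly \cite{Sly10}, and they were used for $\BIS$-hardness in \cite{GJ12,CGG16}. We build ours from an arbitrary finite graph, using an inequality of N.~Ruozzi \cite{Ruo12} in place of a second moment calculation.

\section{Preliminaries}

\subsection{The Ising polynomial with local fields}
We have $Z(G;\beta,\lambda,\gamma)=\lambda^{|V(G)|}Z(G;\gamma,1/\lambda,\beta)$, and the case $\beta=\gamma$ is covered by \cite{JS93}. From now on $\beta<\gamma$ are positive rationals with $\beta\gamma>1$. In particular $\gamma>1$.

We write a symmetric function $B$ on $\{0,1\}^2$ as the triple $(B(0,0),B(0,1),B(1,1))$. The edge interaction is $A=(\gamma,1,\beta)$. Given \emph{activities} $\lambda_v>0$, the weight of $s\in\{0,1\}^{V(G)}$ is
\[
\prod_{v\in V(G)}\lambda_v^{s_v}\prod_{uv\in E(G)}A(s_u,s_v)\,.
\]
The partition function is the sum of the weights, and the Gibbs measure is proportional to them. The \emph{odds} of $v$ are $\Pr(s_v=1)/\Pr(s_v=0)$. With $g=\sqrt{\gamma/\beta}$ we have
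\begin{equation}\label{eq:ising}
A(s,s')=g^{1-s-s'}(\beta\gamma)^{[s=s']/2}\,.
\end{equation}
So the system is a symmetric Ising model in which a vertex of degree $d$ has activity $\lambda_vg^{-d}$. A loop adds two to the degree.

Let
\[
f(x)=\frac{1+\beta x}{\gamma+x}\,.
\]
This function is increasing, with $f(0)=1/\gamma$ and $f(1)<1$. Suppose a subgraph hangs from $v$ by a single edge $vu$, and $u$ has odds $x$ in that subgraph. Summing out the subgraph multiplies $\lambda_v$ by $f(x)$.

\subsection{Complexity of approximate counting}
For $\A\subseteq(0,\infty)$, let $\Ferro(\A)$ be the problem of approximating the partition function of a graph with rational activities in $\A$. Thus $\Ferro(\{\lambda\})$ is the problem of approximating $Z(G;\beta,\lambda,\gamma)$.

Hardness and equivalence refer to the randomized approximation-preserving reductions of \cite{DGGJ04}. Real parameters in our reductions are rounded to polynomially many bits, which has a negligible effect. All the problems $\Ferro(\A)$ reduce to $\BIS$ by (\ref{eq:ising}) and \cite{GJ07}.

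A polynomial-time approximate sampler for all graphs with activities in $\A$ gives an FPRAS for $\Ferro(\A)$. Indeed, adding an edge $uv$ multiplies the partition function by $\E A(s_u,s_v)$, and $A$ lies between two positive constants.

We reduce from the following problem. It is the anti-ferromagnetic Ising model of \cite{CGG16} on bipartite graphs, with the spins on one side reversed; see also \cite[Section 2]{LLZ14}.

\begin{prop}[\cite{CGG16}]\label{prop:source}
There are constants $\Delta$ and $K>0$, and a finite set of logarithms of rationals, such that the following is $\BIS$-hard. Given a graph $F$ of maximum degree at most $\Delta$ and numbers $a_i$ from that set, approximate
\[
Z_F=\sum_{\tau\in\{0,1\}^{V(F)}}\exp\Big(K\sum_{ij\in E(F)}\tau_i\tau_j+\sum_ia_i\tau_i\Big)\,.
\]
\end{prop}

\subsection{Correlation inequalities}
A positive function $w$ on $\{0,1\}^n$ is \emph{log-supermodular} if $w(s\vee s')w(s\wedge s')\ge w(s)w(s')$. Our Gibbs measures are log-supermodular, and so are their marginals \cite{AD78}. Under such a measure, increasing functions have non-negative covariance \cite{FKG71}. We write $\mathrm H$ for entropy. The next statement is a special case of the theorem that the Bethe partition function is a lower bound for log-supermodular models.

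\begin{prop}[\cite{Ruo12}]\label{prop:ruozzi}
Let $Z=\sum_s\prod_aw_a(s_a)$, where each $w_a$ is a log-supermodular function of some of the Boolean variables, and each variable occurs in exactly two factors. Let $q_a$ be distributions on the variables of the factors, such that the two containing the variable $i$ give it the same marginal $q_i$. Then
\[
\log Z\ge\sum_a\big(\E_{q_a}\log w_a+\mathrm H(q_a)\big)-\sum_i\mathrm H(q_i)\,.
\]
\end{prop}

\section{Gadgets and the Susceptibility}\label{se:gadgets}

\subsection{Small activities}
A uniform field $\lambda$ need not simulate activities just below $\lambda$, but it always simulates all sufficiently small ones. Recursive tree gadgets were used for a similar purpose, at large $\lambda$, in \cite{LLZ14}.

\begin{lem}\label{lem:fields}
For every $L\ge1$ there is a rational $x_*\in(0,1/L]$ with the following property. For every rational $\lambda\in[1/L,L]$, the problem $\Ferro(\A_\lambda)$ reduces to $\Ferro(\{\lambda\})$, where
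\[
\A_\lambda=\{\lambda\gamma^{-j}:j\ge0\}\cup(0,x_*]\,.
\]
The reduction maps simple graphs to simple graphs.
\end{lem}

\begin{proof}
We first allow \emph{pins}, which are leaves with odds $0$. Put $\ell(x)=\log(\gamma f(x))$. This function is increasing and concave, with $\ell(0)=0$ and $0<\ell'(0)\le\beta$. A root of activity $\lambda$, whose $k$ children have odds $y_1,\dots,y_k$ in their subtrees, has odds
\[
\lambda\gamma^{-k}\exp\sum_i\ell(y_i)\,.
\]
Taking only pins as children gives $\lambda\gamma^{-k}$. For $0<x\le\lambda$, let $k(x)$ be the least $k$ with $\lambda\gamma^{-k}\le x$, and let $t(x)=\log(x\gamma^{k(x)}/\lambda)\in[0,\log\gamma)$. To approach $x$, we need at most $k(x)$ children whose $\ell$-values sum to nearly $t(x)$. The remaining places are filled with pins. The constants below depend only on $\beta,\gamma,L$.

Fix $\eta>0$ with $1-e^{-\eta}\le\min\{1/2,\gamma^{-2}\}$, and fix $j_0$ with $\ell(L\gamma^{-j_0})\le\eta$. Use $\lfloor t(x)/\ell(\lambda\gamma^{-j_0})\rfloor$ children with odds $\lambda\gamma^{-j_0}$. There is room for them whenever $x$ is at most some constant $x_1$, and the root then has odds in $[e^{-\eta}x,x]$. By concavity, for every $0<t\le t_1=\ell(x_1)$ there is a tree whose $\ell$-value lies in $[e^{-\eta}t,t]$.

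Now use these trees greedily as children. Starting from $t(x)$, a constant number of them bring the remainder below $t_1$, and each further one divides the remainder by at least $\gamma^2$. Hence $\frac12\log_\gamma(1/x_*)+O(1)$ children bring it below $\ell(x_*)$. This number is less than $k(x_*)$ when $x_*$ is small enough. Fix such an $x_*\le\min\{1/L,1/(2\beta)\}$. The trees used in the greedy step then have bounded size.

We claim that for $x\in[0,x_*]$ and $j\ge0$ there is a tree with $O(j^2+1)$ vertices and odds in $[x-2^{-j}x_*,x]$. If $x\le2^{-j}x_*$, take a pin. Otherwise $k(x)=O(j)$. The greedy step leaves a free place and a remainder $\ell(x')$ with $x'\le x_*$. Put the tree for $(x',j-1)$ in that place. The exponent then falls short by at most $\beta2^{1-j}x_*$, so the odds fall short by at most $x\beta2^{1-j}x_*\le2^{-j}x_*$. This proves the claim, and the tree is found in polynomial time.

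Finally we replace each pin by a rooted clique $K_k$. Relative to the empty set, every edge meeting $S$ costs a factor of at most $\zeta=\max\{1,\beta\}/\gamma<1$. So the root of the clique has odds at most $\delta=(1+\lambda\zeta^{(k-1)/2})^k-1$, which is exponentially small in $k$. Since $0\le d\log f/d\log x\le1$, each replacement changes the logarithm of the odds at the root of the tree by at most $\beta\delta$.

Given an $n$-vertex input and an accuracy $\varepsilon$, we attach at each vertex a gadget that realizes its activity within a factor $e^{\pm\varepsilon/(2n)}$. The normalizing factors of the gadgets are computable in polynomial time.
\end{proof}

In the rest of the paper, $\A$ is either the set $\A_\lambda$ of Lemma~\ref{lem:fields}, or the interval $(0,\lambda]$ with $\lambda\ge1$ and $x_*=1$. In both cases
\begin{equation}\label{eq:closure}
\{\lambda\}\cup(0,x_*]\subseteq\A\subseteq(0,\lambda],\qquad
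x,y\in\A\ \Longrightarrow\ x/\gamma,\ xy/\lambda\in\A\,.
\end{equation}
An \emph{instance} is a graph with activities in $\A$. Whenever an algorithm or a reduction is involved, $\lambda$ is rational. If $\beta<1$, everything below is also valid when all instances are required to be simple.

\begin{lem}[Links]\label{lem:link}
There is $J_*>0$, depending only on $\beta,\gamma,x_*$, such that the following holds. Let $u\ne v$ have activities at most $x_*/\gamma$, and let $0\le J\le J_*$. An extra weight $e^{Js_us_v}$ can be realized, up to a known constant, by adding one vertex and multiplying the activities of $u$ and $v$ by a factor of at most $\gamma$.
\end{lem}

\begin{proof}
Add a common neighbour of activity $\gamma^2y\le x_*$, and put $b=\beta\gamma$. Summing it out gives $\gamma^{2-s_u-s_v}(1+yb^{s_u+s_v})$. This is a constant times $\alpha^{s_u+s_v}e^{Js_us_v}$, where
\[
\alpha=\frac{1+yb}{\gamma(1+y)}\ge\frac1\gamma\,,\qquad e^J=1+\frac{y(b-1)^2}{(1+yb)^2}\,.
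\]
Small values of $y$ give all small values of $J$. Divide both activities by $\alpha$.
\end{proof}

\subsection{Probes}

\begin{defn}[The susceptibility]\label{def:chi}
Let $\kappa=x_*/(10\beta\gamma^3)$. A \emph{probe} is a vertex of degree one and activity $\kappa$. The \emph{susceptibility} $\chi=\chi(\A)\in[0,\infty]$ is the supremum, over all instances, of the largest eigenvalue of the covariance matrix of the spins of the probes.
\end{defn}

Given the spin $s$ of its neighbour, a probe has odds $\kappa/\gamma$ or $\kappa\beta$. Its conditional mean is therefore a constant plus $\vartheta s$, where $\vartheta>0$ is a constant.

\begin{lem}\label{lem:probe}
Let $u_1,\dots,u_k$ be vertices of an instance, with repetitions allowed. Suppose that a vertex which occurs $j\ge1$ times has activity at most $x_*\gamma^{-j}$. Then for all real $\xi_1,\dots,\xi_k$,
\[
\Var\Big(\sum_i\xi_is_{u_i}\Big)\le\chi\,\vartheta^{-2}\sum_i\xi_i^2\,.
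\]
\end{lem}

\begin{proof}
For each $i$, attach a probe to $u_i$ and divide the activity of $u_i$ by $f(\kappa)\ge1/\gamma$. The result is an instance, and the law of the old spins is unchanged. Given the old spins, the $\xi$-weighted sum of the new probes has mean $\vartheta\sum_i\xi_is_{u_i}$ plus a constant. Its variance is at least the variance of this conditional mean.
\end{proof}

\subsection{Instances with large susceptibility}
The following examples use only simple graphs. In each of them, the sum of $n$ probes has variance $\Omega(n^2)$.

\begin{lem}\label{lem:large}
If $f(\lambda)\ge1$, then $\chi=\infty$.
\end{lem}

\begin{proof}
Suppose first that $f(\lambda)>1$. Attach $n$ probes to a vertex of activity $\lambda$, where $n$ is large. As $f(\kappa)<1$, we can attach further leaves of activity $\lambda$ until the odds of the centre lie in $[1,f(\lambda)]$. The sum of the probes has variance $\Omega(n^2)$.

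Now let $f(\lambda)=1$. Then $\lambda=1/r$, where $r=(\beta-1)/(\gamma-1)\in(0,1)$. Put $A_t=(1+t,1,1+rt)$, so that $A=A_{\gamma-1}$. Joining $A_t$ and $A_{t'}$ in series through a vertex of activity $\lambda$ gives a multiple of $A_{t''}$, where $t''=tt'/(1+\lambda+t+t')$. So paths realize $A_t$ for arbitrarily small values of $t$.

Take $n$ core vertices of activity $\lambda$. From each, hang two paths of a fixed large length, one ending in a probe and the other in a vertex of activity $x\in(0,x_*]$. As $x$ varies, the effective activity $\lambda'$ of a core vertex sweeps out an interval $I$ as close to $\lambda$ as we wish. Since $\log(1/r)>2(1-r)/(1+r)$, we may assume that $\log\lambda'>2(1-r)/(1+r)$ on the closure of $I$.

Join all pairs of core vertices by $A_t$. For small $t$, we can choose $n$ and $x$ so that
\[
\lambda'=\Big(\frac{1+t}{1+rt}\Big)^{(n-1)/2}\in I\,.
\]
By (\ref{eq:ising}), the core is then a Curie--Weiss model in zero field. Its coupling for $\pm1$ spins is $J=\frac14\log((1+t)(1+rt))$. As $t\to0$, we have $n\to\infty$ and
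\[
nJ=\frac{(1+r)\log\lambda'}{2(1-r)}+o(1)\,,
\]
which stays above $1$ by a constant. The sum of the core spins therefore has variance $\Omega(n^2)$; see \cite{Ell85}. The conditional mean of each probe is an affine function of its core spin with a fixed positive slope, so the same is true of the sum of the probes.
\end{proof}

\begin{lem}\label{lem:regular}
There is $d_0$, depending only on $\beta\gamma$, such that $\chi=\infty$ whenever $g^d/f(\kappa)\in\A$ for some integer $d\ge d_0$.
\end{lem}

\begin{proof}
For large $d$ there are arbitrarily large simple $d$-regular graphs in which each set $S$ of at most half of the $n$ vertices has at least $d|S|/4$ outgoing edges \cite{Bol88}. Give each vertex activity $g^d/f(\kappa)$ and one probe. By (\ref{eq:ising}), the regular graph carries an Ising model in zero field. The event $n/4\le|S|\le3n/4$ has probability at most $2^n(\beta\gamma)^{-dn/32}$, which tends to $0$ if $d$ is large. By symmetry $\Var|S|=\Omega(n^2)$, and the sum of the probes inherits this bound.
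\end{proof}

\section{Computation when the Susceptibility is Finite}\label{se:algorithm}

In this section we assume that $\chi<\infty$, and we construct an FPRAS. By Lemma~\ref{lem:large}, $f(\lambda)<1$.

\subsection{Splitting an edge}
For $\rho\ge0$, let
\[
B_0=(1,1,1),\qquad
B_1=\begin{cases}(1,0,\lambda^{-1})&\text{if }\beta\ge1,\\(1,\gamma^{-1},\gamma^{-2})&\text{if }\beta<1,\end{cases}
\qquad B_2=(1,\rho,\rho^2)\,.
\]

\begin{lem}\label{lem:split}
There is a rational $\rho$ with $0<\rho\le x_*/(\lambda\gamma)$ for which $A=c_0B_0+c_1B_1+c_2B_2$ with $c_0,c_1,c_2>0$.
\end{lem}

\begin{proof}
At $\rho=0$ the three triples are linearly independent, so the coefficients are continuous near $\rho=0$. Their values there are
\[
(c_0,c_1,c_2)=\begin{cases}
\big(1,\ \lambda(\beta-1),\ \gamma-1-\lambda(\beta-1)\big)&\text{if }\beta\ge1,\\[2pt]
\Big(\dfrac{\beta\gamma-1}{\gamma-1},\ \dfrac{\gamma^2(1-\beta)}{\gamma-1},\ \beta\gamma-1\Big)&\text{if }\beta<1.
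\end{cases}
\]
As $f(\lambda)<1$, all of them are positive, except for $c_1$ when $\beta=1$. In that case $c_1=\lambda c_2\rho(1-\rho)$, which is positive for small $\rho>0$.
\end{proof}

Replacing $A$ by $B_i$ on an edge $uv$ with $u\ne v$ has the following effect.
\begin{itemize}
\item $B_0$ deletes the edge.
\item If $\beta\ge1$, then $B_1$ contracts the edge to a vertex of activity $\lambda_u\lambda_v/\lambda$. If $\beta<1$, it deletes the edge and divides both activities by $\gamma$.
\item $B_2$ deletes the edge and multiplies both activities by $\rho$. We say that the edge is \emph{damped}.
\end{itemize}
By (\ref{eq:closure}), each outcome is again an instance. If $\beta<1$, simple graphs stay simple.

\subsection{The Markov chain}
Let $G$ be an instance with $n$ vertices, $m\ge1$ edges and Gibbs measure $\mu$. For an edge $e=uv$, write $s_e=(s_u,s_v)$.

\begin{algorithm}\label{alg}
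One step from the configuration $s$ is performed as follows.
\begin{enumerate}
\item Go through the edges in a uniformly random order. If the current edge $e$ is a loop, or has become one through earlier contractions, skip it. Otherwise choose the outcome $i\in\{0,1,2\}$ with probability $c_iB_i(s_e)/A(s_e)$, and apply it.
\item The resulting instance has no edges except loops. Sample its spins independently from its Gibbs measure, and give each vertex of $G$ the spin of the vertex into which it was contracted.
\end{enumerate}
\end{algorithm}

A \emph{history} of length $k$ is a list $\omega=((e_1,i_1),\dots,(e_k,i_k))$ of the first $k$ edges and their outcomes, with $i_j=*$ for a skipped edge. Let $G_\omega$ be the resulting instance, and let $\mu_\omega$ be its Gibbs measure, viewed on $\{0,1\}^{V(G)}$. Let $w_\omega(s)$ be the weight of $s$ in $G$ after the factor $A(s_{e_j})$ is replaced by $c_{i_j}B_{i_j}(s_{e_j})$ for each $j$ with $i_j\ne*$.

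If $s$ is drawn from $\mu$, then the pair $(s,\omega)$ has probability
\begin{equation}\label{eq:joint}
\frac{(m-k)!}{m!}\cdot\frac{w_\omega(s)}{Z(G)}\,,
\end{equation}
where $Z(G)$ is the partition function. Hence $\mu_\omega$ is the law of $s$ given $\omega$. For a function $\varphi$ of the spins, put
\[
V_k=\E\big[\Var_{\mu_\omega}\varphi\big]\,,
\]
where $\omega$ has length $k$. Then $V_0=\Var_\mu\varphi$. Algorithm~\ref{alg} samples a complete history given $s$, and then samples $s$ given that history. So it is reversible and positive semidefinite, and its Dirichlet form at $\varphi$ is $V_m$.

After a complete history, the spins of $G_\omega$ are independent and have odds at most $\lambda$, since a loop contributes a factor $\beta/\gamma<1$. Every $\mu_\omega$ is a mixture of such measures. Therefore, for every history $\omega$ and every $W\subseteq V(G)$,
\begin{equation}\label{eq:zero}
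\mu_\omega(s_v=0\text{ for all }v\in W)\ge(1+\lambda)^{-|W|}\,.
\end{equation}

\subsection{The spectral gap}
For $i=0,1$, let $\psi_i=c_iB_i/(c_2B_2)$. These are non-negative functions on $\{0,1\}^2$, bounded by a constant $M$. If $e$ is damped in $\omega$, define
\[
D(\omega,e)=\sum_{i=0,1}\Cov_{\mu_\omega}\big(\varphi,\psi_i(s_e)\big)^2\,.
\]

\begin{lem}\label{lem:bessel}
For every history $\omega$, we have $\sum_eD(\omega,e)\le C_1\Var_{\mu_\omega}\varphi$. Here the sum is over the damped edges, and $C_1=4M^2\chi\vartheta^{-2}$.
\end{lem}

\begin{proof}
All moments are taken under $\mu_\omega$. Fix $i$, let $\xi_e=\Cov(\varphi,\psi_i(s_e))$, and put
\[
X=\sum_e\xi_e\psi_i(s_e),\qquad Y=M\sum_{e=uv}|\xi_e|(s_u+s_v)\,.
\]
Both $Y+X$ and $Y-X$ are increasing. Their covariance is non-negative, so $\Var X\le\Var Y$.

A vertex of $G_\omega$ that carries $j\ge1$ ends of damped edges has activity at most $\lambda\rho^j\le x_*\gamma^{-j}$. Lemma~\ref{lem:probe} therefore gives $\Var Y\le2M^2\chi\vartheta^{-2}\|\xi\|^2$. By the Cauchy--Schwarz inequality,
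\[
\|\xi\|^4=\Cov(\varphi,X)^2\le2M^2\chi\vartheta^{-2}\,\|\xi\|^2\,\Var\varphi\,.
\]
Divide by $\|\xi\|^2$ and sum over $i$.
\end{proof}

\begin{lem}\label{lem:step}
There is a constant $C$, independent of $G$ and $\varphi$, such that $V_{k-1}\le(1+C/k)V_k$ for $1\le k\le m$.
\end{lem}

\begin{proof}
Condition on a history of length $k-1$ and on the next edge $e$. If $e$ is skipped, the conditional variance does not change. Otherwise let $\omega_0,\omega_1,\omega_2$ be the three extensions, let $P_0,P_1,P_2$ be their conditional probabilities, and write $\E_i$ for expectation under $\mu_{\omega_i}$. Since $w_{\omega_i}=w_{\omega_2}\psi_i(s_e)$ for $i=0,1$, we have
\[
P_i=P_2\,\E_2\psi_i(s_e),\qquad
\E_i\varphi-\E_2\varphi=\frac{\Cov_{\mu_{\omega_2}}(\varphi,\psi_i(s_e))}{\E_2\psi_i(s_e)}\,.
\]
By (\ref{eq:zero}), $\E_2\psi_i(s_e)\ge(c_i/c_2)(1+\lambda)^{-2}$. The expected loss of conditional variance at this step is the variance of $\E_i\varphi$ over the outcome $i$. It is at most
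\[
\sum_{i=0,1}P_i(\E_i\varphi-\E_2\varphi)^2\le C_2\,P_2\,D(\omega_2,e)
\]
for a constant $C_2$. Averaging gives
\begin{equation}\label{eq:last}
V_{k-1}-V_k\le C_2\,\E\big[\mathbf 1_{\{i_k=2\}}D(\omega,e_k)\big]\,,
\end{equation}
where $\omega$ has length $k$.

Take a history with $i_k=2$, and move its last pair to position $j\le k$. The result is a valid history. Indeed, $e_k$ was not a loop at the end, so it was not a loop earlier; and damping it has no effect on which other edges are skipped. The move is injective and preserves $w_\omega$. By (\ref{eq:joint}), it also preserves the probability of the history and the measure $\mu_\omega$. Hence, for every $j\le k$,
\[
\E\big[\mathbf 1_{\{i_k=2\}}D(\omega,e_k)\big]\le\E\big[\mathbf 1_{\{i_j=2\}}D(\omega,e_j)\big]\,.
\]
Average over $j$ and apply Lemma~\ref{lem:bessel}. The right-hand side of (\ref{eq:last}) is then at most $C_1C_2V_k/k$.
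\end{proof}

\begin{prop}\label{prop:easy}
If $\chi<\infty$, then Algorithm~\ref{alg} has spectral gap at least $(3m)^{-C}$ on every instance, and $\Ferro(\A)$ has an FPRAS.
\end{prop}

\begin{proof}
Lemma~\ref{lem:step} gives $V_0\le V_m\prod_{k=1}^m(1+C/k)\le(3m)^CV_m$. By (\ref{eq:zero}), the all-zero configuration has probability at least $(1+\lambda)^{-n}$. Started there, the chain is within total variation distance $\varepsilon$ of $\mu$ after $O((3m)^C(n+\log(1/\varepsilon)))$ steps. Each step takes polynomial time.
\end{proof}

\section{Hardness when the Susceptibility is Large}\label{se:hard}

We show that one instance with large susceptibility makes the problem $\BIS$-hard. Many copies of it are joined to produce a density with fluctuations of constant order. This density is then sharpened into a Boolean variable.

\subsection{A first-order phase transition}
Let $0<\theta\le1/4$ be rational. For $p\in[0,1]$, put
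\[
L_p(s,s')=1+\theta(s-p)(s'-p),\qquad q_p(s,s')=\Ber_p(s)\,\Ber_p(s')\,L_p(s,s')\,.
\]
Then $q_p$ is a distribution with both marginals equal to $\Ber_p$. The function $L_p$ is a constant times $\alpha^{s+s'}e^{Jss'}$, where $\alpha\le1$ and $e^J=1+\theta/L_p(0,1)^2$. Define
\[
\phi(p,y)=\sum_{s,s'}q_{p+y}(s,s')\log\frac{L_p(s,s')}{L_{p+y}(s,s')}\,.
\]
This is analytic in $(\theta,p,y)$ near $\{0\}\times[0,1]\times\{0\}$. It vanishes when $\theta=0$ or $y=0$, and its derivative in $\theta$ at $\theta=0$ is $y^2$. So $\partial_y^2\phi(p,0)=2\theta+O(\theta^2)$, uniformly in $p$. We fix $\theta$ so small that, for all $p\in[0,1]$,
\begin{equation}\label{eq:theta}
J\le J_*\qquad\text{and}\qquad\partial_y^2\phi(p,0)\ge\theta\,.
\end{equation}
It depends only on $\beta,\gamma,x_*$.

Assume from now on that $\chi>2/\theta$. Fix an instance $G_0$, with set of probes $U$, whose covariance matrix has a unit eigenvector $\xi$ with eigenvalue $\Lambda>2/\theta$. If $\lambda$ is rational, we may take its activities to be rational. Let $\nu$ be the law of the probe spins, and let $p=(p_u)_{u\in U}$ be their means. Implied constants may depend on $G_0$.

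\begin{defn}[The gadget $\Gamma(\pi,h)$]
Take $N$ left copies and $N$ right copies of $G_0$. A \emph{block} is the set of the $N$ copies of a probe $u$ on one side. For such a block $b$, put $p_b=p_u$, and let $X_b\in[0,1]$ be its average spin. For each $u\in U$, match the two blocks of $u$ by a bijection $\pi_u$, and give every matched pair the weight $L_{p_u}$. Finally, multiply the activities in each block $b$ by $e^{h_b}$.
\end{defn}

Let $h_0=\log(2\beta\gamma)$. If $\|h\|_\infty\le h_0$, then Lemma~\ref{lem:link} realizes $\Gamma(\pi,h)$ as an instance. The vertices in its blocks have activity at most $2\beta\gamma^2\kappa=x_*/(5\gamma)$.

\begin{lem}\label{lem:jump}
There is $v_0>0$ such that the following holds for all large $N$. If the $\pi_u$ are uniform and independent, then with probability at least $1-1/N$ there are $h$ with $\|h\|_\infty\le h_0$ and a block $b$ such that $\Var X_b\ge v_0$ in $\Gamma(\pi,h)$.
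\end{lem}

\begin{proof}
Normalize the partition function as
\[
Z_\pi(h)=\E_{\nu^{\otimes2N}}\Big[e^{N\sum_bh_bX_b}\prod_{\text{matched pairs}}L_{p_u}\Big]\,.
\]

We first bound it from below. For small $|t|$, let $\nu_t(\tau)=\nu(\tau)(1+t\,\xi\cdot(\tau-p))$. This distribution has mean $p+t\Lambda\xi$, and its relative entropy with respect to $\nu$ is $\Lambda t^2/2+O(t^3)$. Apply Proposition~\ref{prop:ruozzi}, with $\nu_t$ on every copy and $q_{p_u+t\Lambda\xi_u}$ on every matched pair of type $u$. A matched pair, together with the entropy terms of its two variables, contributes exactly $\phi(p_u,t\Lambda\xi_u)$. Average the resulting bounds for $t$ and $-t$. The terms linear in $t$ cancel, and (\ref{eq:theta}) gives
\[
\frac1N\log Z_\pi(h)\ge\sum_bh_bp_b+t^2\Big(\frac\theta2\Lambda^2-\Lambda\Big)+O(|t|^3)\,,
\]
with an error term that does not depend on $N,\pi,h$. As $\Lambda>2/\theta$, there is a constant $c>0$ such that, for all $N,\pi,h$,
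\begin{equation}\label{eq:lower}
Z_\pi(h)\ge\exp\Big(N\sum_bh_bp_b+cN\Big)\,.
\end{equation}

Next we bound the contribution of densities near $p$. Let $Z_\pi^\delta$ be the part of $Z_\pi(0)$ in which $|X_b-p_b|\le\delta$ for all $b$. Fix the spins of the two blocks of $u$, with averages $X$ and $X'$. A random permutation of the right spins has the law of $N$ independent $\Ber_{X'}$ variables conditioned to have sum $NX'$. That sum is the mode, so the conditioning event has probability at least $1/(N+1)$. Writing $s_1,\dots,s_N$ for the left spins, we get
\[
\E_{\pi_u}\prod L_{p_u}\le(N+1)\prod_{i=1}^N\big(1+\theta(s_i-p_u)(X'-p_u)\big)\le(N+1)\,e^{N\theta(X-p_u)(X'-p_u)}\,.
\]
By Markov's inequality, with probability at least $1-1/N$,
\begin{equation}\label{eq:upper}
Z_\pi^\delta\le N(N+1)^{|U|}e^{N\theta|U|\delta^2}\,.
\end{equation}
Fix $\delta>0$ with $\theta|U|\delta^2+2|U|h_0\delta<c/2$, and let $\pi$ satisfy (\ref{eq:upper}).

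Every configuration has positive weight, so there is an $h$ for which $\E X_b=p_b$ for all $b$. Given all other spins, a vertex of $b$ has odds in $e^{h_b}[\kappa/(2\gamma),2\kappa\beta]$. The odds $p_b/(1-p_b)$ lie in $[\kappa/\gamma,\kappa\beta]$. It follows that $|h_b|\le h_0$.

For this $h$, (\ref{eq:lower}) and (\ref{eq:upper}) show that all the $X_b$ are within $\delta$ of their means with probability at most $e^{-cN/2+O(\log N)}\le1/2$. So $\sum_b\Var X_b\ge\delta^2/2$, and we may take $v_0=\delta^2/(4|U|)$.
\end{proof}

The sum of the spins in this block has variance at least $v_0N^2$. Applying Lemma~\ref{lem:probe} and letting $N$ grow, we obtain the following gap.

\begin{prop}\label{prop:gap}
Either $\chi\le2/\theta$ or $\chi=\infty$.
\end{prop}

\subsection{From densities to Boolean variables}
An oracle for $\Ferro(\A)$ lets us impose ferromagnetic quadratic interactions between densities.

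\begin{lem}\label{lem:meanfield}
Let $\|h\|_\infty\le h_0$, and let $X_1,\dots,X_n$ be independent copies of a block density of $\Gamma(\pi,h)$. Let
\[
Q=\sum_{i\le j}J_{ij}X_iX_j+\sum_ik_iX_i\,,
\]
where $J_{ij}\ge0$ and the absolute values of the coefficients sum to at most $T$, with $T\ge1$. Let $0<\delta<1$, and let $N$ be at least a sufficiently large constant times $(T/\delta)^4$. With an oracle for $\Ferro(\A)$, we can estimate $\E e^Q$ within a factor $1\pm\delta$, in time polynomial in $N$ and $n$, with exponentially small failure probability.
\end{lem}

\begin{proof}
Take $n$ copies of the gadget. To realize the linear terms, multiply the activities in the chosen block of copy $i$ by $e^{k_i/N}$. They remain below $x_*/\gamma$.

Let $J=\sum J_{ij}$, and assume that $J>0$. Let $R$ be a large constant times $(T/\delta)^2$. We add $R$ independent random links, each of strength $J/R\le J_*$. For each link, choose $(i,j)$ with probability $J_{ij}/J$, and then choose independent uniform end-points in the blocks of copies $i$ and $j$. With probability at least $1-2R^2/N$, all the end-points are distinct, and Lemma~\ref{lem:link} gives an instance.

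Fix a configuration. The links contribute a weight $e^Y$, where $Y$ is a sum of $R$ independent variables in $[0,J/R]$ with $\E Y=\sum J_{ij}X_iX_j$. By the inequalities of Jensen and Hoeffding,
\[
\E\big(e^{Y-\E Y}-1\big)^2\le e^{J^2/(2R)}-1\le J^2/R\,.
\]
Summing over configurations, the expected relative error in the partition function is at most $J/\sqrt R$. So with probability at least $9/10$ the links give an instance, and the error is at most $\delta/4$.

We use the oracle to estimate the partition function of this instance, and divide by the $n$-th power of an estimate for one gadget. Taking the median of independent repetitions makes the failure probability exponentially small.
\end{proof}

For a finitely supported random variable $X$ in $[0,1]$, let $\E_{J,k}$ denote expectation after reweighting by $e^{JX^2+kX}$.

\begin{lem}\label{lem:twopoint}
Suppose that $\Var X\ge v_0$ and $\eta>0$. There are $J\in[0,1/\eta]$, $k\in[-2/\eta,0]$ and $\alpha_1,\alpha_2\in[0,1]$ such that
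\[
\Var_{J,k}X\ge v_0\qquad\text{and}\qquad\E_{J,k}\big[(X-\alpha_1)^2(X-\alpha_2)^2\big]\le\eta\,.
\]
\end{lem}

\begin{proof}
Define the smooth function $k(J)$ by $\E_{J,k(J)}X=\E X$, so that $k(0)=0$. Differentiating shows that $X^2+k'(J)X$ is uncorrelated with $X$. After subtracting its mean, it is therefore the monic quadratic $P(X)$ orthogonal to $1$ and $X$. The roots $\alpha_1,\alpha_2$ of this orthogonal polynomial are real and lie in $[0,1]$. Hence $k'(J)=-\alpha_1-\alpha_2\in[-2,0]$. Moreover,
\[
\frac d{dJ}\Var_{J,k(J)}X=\E_{J,k(J)}\big[X^2P(X)\big]=\E_{J,k(J)}\big[P(X)^2\big]\ge0\,.
\]
So the variance is non-decreasing. It never exceeds $1/4$, so its derivative is at most $\eta$ for some $J\le1/\eta$.
\end{proof}

\subsection{The reduction}

\begin{prop}\label{prop:hard}
If $\chi>2/\theta$, then $\Ferro(\A)$ is $\BIS$-hard.
\end{prop}

\begin{proof}
Let $F$ and $(a_i)$ be an input as in Proposition~\ref{prop:source}, with $n$ vertices and required accuracy $\varepsilon$. Let $\eta$ be a small constant times $(\varepsilon/n)^2$. Take $N$ to be a sufficiently large fixed power of $1/\eta$, so that all the uses of Lemma~\ref{lem:meanfield} below are allowed. Choose $\pi$ at random.

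\emph{Finding the gadget.} By Lemmas~\ref{lem:jump} and \ref{lem:twopoint}, with high probability there are a block $b$ and parameters $h,J,k,\alpha_1,\alpha_2$ for which $X=X_b$ satisfies the conclusion of Lemma~\ref{lem:twopoint}. The number of parameters is constant. Rounding them to multiples of $\eta/N$ changes the two quantities in that conclusion by $O(\eta)$. So there are polynomially many candidates to test.

For each candidate, Lemma~\ref{lem:meanfield} gives $\E_{J,k}e^{j\eta X}$, for $1\le j\le4$, within $\eta^5$. Since $(e^{\eta X}-1)/\eta=X+O(\eta)$, this gives the first four moments of $X$ under $\E_{J,k}$ within $O(\eta)$. In this way we find a candidate with
\[
\Var_{J,k}X\ge v_0/2,\qquad\E_{J,k}\big[(X-\alpha_1)^2(X-\alpha_2)^2\big]=O(\eta)\,.
\]
From now on, expectations refer to this reweighted law. We have
\[
\Var X\le\E\Big(X-\frac{\alpha_1+\alpha_2}2\Big)^2=\frac{(\alpha_2-\alpha_1)^2}4+O(\sqrt\eta)\,,
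\]
so $|\alpha_2-\alpha_1|$ is bounded below by a positive constant. Put $Y=(X-\alpha_1)/(\alpha_2-\alpha_1)$ and $y=\E Y$. Then $Y$ is bounded and $\E|Y(Y-1)|=O(\sqrt\eta)$. Also,
\[
y(1-y)=\Var Y-\E[Y(Y-1)]\ge v_0/4\,.
\]
We know $y$ within $O(\eta)$.

For bounded $t$, the function $e^{tY}$ differs from its linear interpolation at $0$ and $1$ by $O(|Y(Y-1)|)$. Hence
\begin{equation}\label{eq:bern}
\E e^{tY}=\big(1+O(\sqrt\eta)\big)\,(1-y+ye^t)\,.
\end{equation}

\emph{Simulating $F$.} Let $Y_1,\dots,Y_n$ be independent copies of $Y$. Put $a_i'=a_i-\log(y/(1-y))$, and consider
\[
W=\E\exp\Big(K\sum_{ij\in E(F)}Y_iY_j+\sum_ia_i'Y_i\Big)\,.
\]
The degrees of $F$ are bounded. So, given the other variables, the integrand depends on $Y_i$ through a factor $e^{tY_i}$ with $t$ bounded. By (\ref{eq:bern}), we can replace the $Y_i$ one at a time by independent $\Ber_y$ variables, which gives
\[
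W=e^{O(n\sqrt\eta)}(1-y)^nZ_F\,.
\]
Using our estimate of $y$ in place of $y$ adds an error of only $O(n\eta)$ to the exponent.

Finally, write $W$ in terms of the original densities $X_i$, including the reweighting factors $e^{JX_i^2+kX_i}$. Up to a known factor, it is a ratio of two expectations of the kind in Lemma~\ref{lem:meanfield}. The quadratic coefficients are non-negative, and $T=O(n/\eta)$. We can therefore estimate $W$, and with it $Z_F$, within a factor $e^{\pm\varepsilon}$.
\end{proof}

\section{Proofs of Theorems \ref{th:A}, \ref{th:B} and \ref{th:C}}

We can now state Theorem~\ref{th:A} together with its criterion.

\begin{thm}\label{th:precise}
Let $\beta<\gamma$ and $\lambda$ be positive rationals with $\beta\gamma>1$, and let $\chi=\chi(\A_\lambda)$.
\begin{enumerate}
\item If $\chi<\infty$, then $Z(G;\beta,\lambda,\gamma)$ has an FPRAS.
\item If $\chi=\infty$, then approximating $Z(G;\beta,\lambda,\gamma)$ is $\BIS$-equivalent.
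\end{enumerate}
If $\beta<1$, both statements also hold for simple graphs, with $\chi$ defined over simple instances.
\end{thm}

\begin{proof}
The first statement is Proposition~\ref{prop:easy}, since $\lambda\in\A_\lambda$. The second follows from Proposition~\ref{prop:hard} and Lemma~\ref{lem:fields}. The only operation in the paper that can create a loop or parallel edges is the contraction in Section~\ref{se:algorithm}, and it is not used when $\beta<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}]
For $\lambda\le1$, (\ref{eq:ising}) gives an Ising model whose fields all favour the same spin, and there is an FPRAS \cite{JS93,GJ07}.

For real $\lambda\ge1$, take $\A=(0,\lambda]$ and $x_*=1$, and write $\chi(\lambda)$ for the susceptibility. The constants $\kappa$ and $\theta$ do not depend on $\lambda$. The function $\chi(\lambda)$ is non-decreasing, and it is infinite for large $\lambda$ by Lemma~\ref{lem:regular}. Put
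\[
\lambda^*=\inf\{\lambda\ge1:\chi(\lambda)=\infty\}\,.
\]
For rational $\lambda>\lambda^*$, Proposition~\ref{prop:hard} applies.

Let $1<\lambda\le\lambda^*$. By Proposition~\ref{prop:gap}, $\chi(\lambda')\le2/\theta$ for all $\lambda'\in[1,\lambda)$. Every instance with activities at most $\lambda$ is a limit of instances with the same probes and with activities below $\lambda$. Hence $\chi(\lambda)\le2/\theta$, and Proposition~\ref{prop:easy} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:C}]
Let $\beta=2/g$ and $\gamma=2g$, where $g$ is a large perfect square. Then $\beta\gamma=4$, so the integer $d_0$ of Lemma~\ref{lem:regular} does not depend on $g$. We consider the $k$ values $d=d_0,\dots,d_0+k-1$.

Apply Lemma~\ref{lem:fields} with $L=g^{d_0+k+1}$. This fixes one value of $\kappa$ for all $\lambda\in[1,L]$. We have $1\le\gamma f(\kappa)\le1+\beta\kappa\le2$, so the rational number $\lambda=g^d/f(\kappa)$ lies in $[g^{d+1},2g^{d+1}]$. At this field the problem is $\BIS$-equivalent on simple graphs, by Lemma~\ref{lem:regular} and Theorem~\ref{th:precise}.

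Now take $\lambda=g^{d+3/2}$. By (\ref{eq:ising}), whatever the other spins are, the odds of a vertex of degree $j$ are within a factor $2^j$ of $g^{d+3/2-j}$. So one fixed spin of that vertex always has conditional probability at most $2^jg^{-|d+3/2-j|}$. The total influence of its neighbours on it is therefore at most
\[
j\,2^jg^{-|d+3/2-j|}\,.
\]
If $g$ is large enough in terms of $d_0+k$, this is at most $1/2$ for every $j\ge 0$ and every $d$ under consideration. Dobrushin's condition then holds on every graph. So the Glauber dynamics mixes in polynomial time \cite{DGJ09}, and there is an FPRAS.

For $g>4$, the hard fields and the easy fields alternate as required.
\end{proof}

\section{Conclusion and Open Problems}

Unless $\BIS$ has an FPRAS, Theorem~\ref{th:precise} describes exactly the ferromagnetic points at which the Ising polynomial can be approximated. For $\beta\neq\gamma$, Algorithm~\ref{alg} then succeeds at every point at which any algorithm does. Theorem~\ref{th:C} shows that, for fixed $\beta$ and $\gamma$, the tractable uniform fields need not form an interval.

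By Proposition~\ref{prop:gap}, infinite susceptibility always has a finite witness. We know of no finite witness for finite susceptibility. Is the criterion decidable, and is the threshold $\lambda^*$ computable? In particular, can $\lambda^*$ be determined from the Bethe free energy alone, or do short cycles affect its value?

For $1\le\beta<\gamma$, the analysis of our chain passes through contractions, and so through graphs with loops and parallel edges. For these parameters, the dichotomy for the problem restricted to simple graphs remains open. It is also open whether the FPRAS can be made deterministic throughout the tractable region.

\end{document}
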